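\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{definition}
\newtheorem{dfn}{Definition}
\theoremstyle{plain}
\newtheorem{prop}{Proposition}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{fact}[prop]{Fact}
\newtheorem*{cond}{Condition $(H_{m,r})$}
\newtheorem*{MainTheorem}{Theorem~\ref{thm:main}}
\newtheorem*{MainCorollary}{Corollary~\ref{cor:tower}}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\SU}{\mathrm{SU}}
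\newcommand{\rU}{\mathrm{U}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\nm}[1]{\lVert#1\rVert}
\newcommand{\pr}[1]{\langle#1\rangle}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dist}{dist}
\numberwithin{equation}{section}

\begin{document}
\title[Nilpotent quotients along congruence towers]{Nilpotent quotients of arithmetic lattices in $\SU(n,1)$ along congruence towers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
Let $E/F$ be a CM extension with $F\neq\Q$, and let $\fP$ be a prime of $E$ that is inert or ramified over $F$. For the standard cocompact lattices in $\SU(n,1)$ attached to $E$, with $n$ large, we prove that every torsion-free nilpotent quotient of the principal congruence subgroup of level $\fP^r$ has class at most $r+2$. The lower bound on $n$ does not depend on $r$. Thus the Malcev Lie algebra is finite-dimensional at every stage of the tower, and no member of the tower is residually torsion-free nilpotent.
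\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Cocompact arithmetic lattices of the simplest type in $\mathrm{SO}(n,1)$ have many nilpotent quotients. By Bergeron, Haglund and Wise \cite{BHW}, they virtually embed in right-angled Artin groups, so they are virtually residually torsion-free nilpotent. Such embeddings do not exist for cocompact lattices in $\SU(n,1)$ with $n\geq2$ (see Py \cite{Py}).

The lattices of the simplest type in $\SU(n,1)$ nevertheless have congruence subgroups with large abelian quotients, by Kazhdan's construction of theta one-forms \cite{Ka}. Nilpotent quotients of higher class are controlled by the kernel of the cup product on $H^1$. Clozel \cite{Cl} and Venkataramana \cite{Ve} proved virtual non-vanishing theorems for cup products. Bergeron, Millson and Moeglin \cite{BMM} described the cohomology in low degrees by theta series, and Stover and Toledo \cite{ST} used cup products to prove residual finiteness of central extensions.

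We consider the question whether a lattice becomes residually torsion-free nilpotent, or at least acquires an infinite-dimensional Malcev Lie algebra, far enough down a congruence tower. We give a negative answer for towers at a non-split prime in large dimension. We know of no earlier bound for the nilpotency class that holds along an infinite tower with unbounded first Betti number.

Let $E$ be a CM field with maximal totally real subfield $F\neq\Q$. Let $(V,h)$ be a hermitian space over $E$ of dimension $N=n+1$, of signature $(n,1)$ at one real place $\tau$ and positive definite at the others. Put $G=\SU(V)$, and fix an $\cO_E$-lattice $L\subset V$ on which $h$ is integral. Fix a prime $\fp$ of $F$ with a single prime $\fP$ of $E$ above it.

For a finite place $v$ of $F$, a \emph{hyperbolic frame of size $m$} in $L_v$ is a system $e_1,\ldots,e_m,f_1,\ldots,f_m\in L_v$ with
\[
h(e_i,e_j)=h(f_i,f_j)=0,\qquad h(e_i,f_j)=\delta_{ij}.
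\]
For a skew-hermitian $b\in M_m(E_v)$, let $u^+(b)\in G(F_v)$ be the element that sends $f_j$ to $f_j+\sum_ib_{ij}e_i$ and fixes the $e_i$ and the orthogonal complement of the frame. Define $u^-(b)$ by exchanging $e$ and $f$. We impose the following condition on a congruence subgroup $\Gamma\subset G(F)$ with closure $K\subset G(\A_f)$.

\begin{cond}
For every finite place $v$ there is a hyperbolic frame of size $m$ in $L_v$ such that $K$ contains $u^\pm(b)$ for all integral $b$ if $v\neq\fp$, and for all $b\equiv0\pmod{\fP^r}$ if $v=\fp$.
\end{cond}

Once a frame at $\fp$ is given, the requirement at $\fp$ holds for some $r$, because $K$ is open. We write $\gr_k\Gamma$ for the $k$-th quotient of the lower central series.

\begin{MainTheorem}
There is an integer $m_0$, depending only on $E$ and $\fp$, with the following property. If $\Gamma$ satisfies Condition $(H_{m,r})$ with $m\geq m_0$, then $\gr_k\Gamma$ is finite for every $k>r+2$.
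\end{MainTheorem}

The standard examples are given by $L=\cO_E^{n+1}$ and
\[
h(x,x)=x_1\bar x_1+\cdots+x_n\bar x_n+\alpha x_{n+1}\bar x_{n+1},
\]
where $\alpha\in\cO_F$ is negative at $\tau$ and positive at the other real places. For a non-zero ideal $\fn\subset\cO_E$, let $\Gamma(\fP^r,\fn)$ consist of the elements of $\SU(L)$ that are trivial modulo $\fP^r$ and fix the last basis vector modulo $\fn$. For $\fn=\cO_E$ this is the principal congruence subgroup $\Gamma(\fP^r)$.

\begin{MainCorollary}
There is $n_0=n_0(E,\fp)$ such that the following statements hold for all $n\geq n_0$, all $\alpha$ and $\fn$, and all $r\geq0$.
\begin{enumerate}
\item Every torsion-free nilpotent quotient of $\Gamma(\fP^r,\fn)$ has class at most $r+2$. In particular, this group is not residually torsion-free nilpotent.
\item Its pro-$\ell$ completion is nilpotent for all but finitely many primes $\ell$.
\item Suppose that $E=\Q(\zeta_5)$, $\fP=(1-\zeta_5)$ and $\alpha=(1-\sqrt5)/2$. Then $b_1(\Gamma(\fP^r))\to\infty$, and for all large $r$ the Malcev Lie algebra of $\Gamma(\fP^r)$ is finite-dimensional and non-abelian.
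\end{enumerate}
\end{MainCorollary}

These results do not decide the question for all subgroups of finite index. The proof does not cover principal level at a split prime or at two primes simultaneously. We also do not know whether the class is unbounded as $r\to\infty$.

The proof starts from the doubling method of Garrett \cite{Ga} and Piatetski-Shapiro and Rallis \cite{GPR}. It expresses the pairing of two products of theta one-forms as a sum over isometries of skew-hermitian planes. Li \cite{Li} used inner product formulas of this kind to prove non-vanishing of cohomology. At $\fp$ we work in a lattice model of the Weil representation, as in Howe \cite{Ho}. The new step is to arrange the basis of this model in a tree so that every relation among the forms below one vertex involves only pairs of forms below a common child. Each level of the tree then increases the nilpotency class by at most one.

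Section~2 recalls the theta one-forms, and Section~3 gives the inner product formula. Section~4 contains the local computations. In Section~5 we locate the kernel of the cup product and prove the theorem and its corollary.

\medskip
\textbf{Notation.}
We write $\A$ and $\A_f$ for the adeles and the finite adeles of $F$. Let $\psi$ be the standard character of $\A/F$, and put $\psi_E=\psi\circ\Tr_{E/F}$. The absolute different of $E$ is $\fd$, and $\mu$ is the group of roots of unity in $E$. For an $F$-group $M$, we put $[M]=M(F)\backslash M(\A)$; compact quotients have volume $1$. The symbol $\cS$ denotes Schwartz--Bruhat functions.

Let $\mathbb B$ be the complex $n$-ball and $\kappa$ its invariant K\"ahler form. We put
\[
\mathcal H^i=\varinjlim_{\Gamma'}H^i(\Gamma'\backslash\mathbb B,\C),
\]
where $\Gamma'$ runs over the congruence subgroups. The transition maps are injective. We always assume $m\geq3$, so that $N\geq 2m\geq6$.

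\section{Theta One-Forms}

\subsection{The Weil Representation}
Let $(W,\pr{\ ,\ })$ be a non-degenerate skew-hermitian space over $E$, and let $W^-$ be the same space with the opposite form. Then $V\otimes_EW$ is a symplectic space over $F$. Let $\omega_W=\omega_{W,\infty}\otimes\omega_{W,f}$ be its smooth adelic Weil representation, with the invariant inner product $(\ ,\ )$ and the theta functional $\theta$. The group $G(\A)$ acts on it canonically.

Orthogonal sums correspond to tensor products, and $\omega_{W^-}=\overline{\omega_W}$. An $E$-linear isometry $\gamma:W\to W'$ induces a unitary $G(\A)$-map $\omega_W\to\omega_{W'}$ that preserves $\theta$. We denote it also by $\gamma$. It is a tensor product of local unitary maps.

Fix frames as in Condition $(H_{m,r})$. They give the mixed model
\begin{equation}\label{eq:mixed}
\omega_{W,f}=\cS\bigl((W\otimes_F\A_f)^m\bigr)\otimes\omega''_W,
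\end{equation}
in which $\omega''_W$ comes from the orthogonal complements of the frames. The special unitary group of the span of a frame acts only on the first factor. Up to the conventions for sign and transposition, $u^+(b)$ multiplies a function by
\begin{equation}\label{eq:unip}
\psi_v\Bigl(\sum_{i,j}b_{ij}\pr{x_i,x_j}\Bigr).
\end{equation}
The element $u^-(b)$ acts in the same way on the Fourier transform, taken with the kernel $\psi_E(\sum_i\pr{x_i,\xi_i})$. The subgroup $\SL_m(E_v)$ of the Levi factor acts by linear substitutions. An isometry $\gamma$ acts by linear substitution on the first factor of \eqref{eq:mixed} and by a unitary map on the second.

\subsection{Cohomology in Degree One}
Let $W$ be a line. We define $\varphi_W\in\omega_{W,\infty}\otimes T_o^*\mathbb B_\C$, where $o$ is the base point of $\mathbb B$. At a real place other than $\tau$, it is the vacuum vector. In the Fock model at $\tau$, it is $\sum_{a=1}^nz_a\otimes\xi_a$, where $(\xi_a)$ is an orthonormal basis of the covectors of type $(1,0)$ or of type $(0,1)$, according to the sign of $W_\tau$.

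For $\phi\in\omega_{W,f}$, the function $g\mapsto\theta(g(\varphi_W\otimes\phi))$ defines a holomorphic or antiholomorphic one-form $\vartheta(\phi)$ on a congruence quotient of $\mathbb B$. Here we have used strong approximation for $G$. The map $\vartheta:\omega_{W,f}\to\mathcal H^1$ is $G(\A_f)$-equivariant.

\begin{fact}[{\cite[\S7]{BMM}, \cite[\S4]{Liu}}]\label{fact:span}
The classes $\vartheta(\phi)$ span $\mathcal H^1$, as $W$ runs over the skew-hermitian lines and $\phi$ over $\omega_{W,f}$.
\end{fact}

The references treat $\rU(V)$ and allow twists by characters of the determinant, which disappear on $G$. Averaging over $K$ shows that $H^1(\Gamma,\C)$ is spanned by the classes $\vartheta(\phi)$ with $\phi\in\omega_{W,f}^K$.

For two lines of the same sign at $\tau$, the coefficients of $\varphi_{W_1}\wedge\varphi_{W_2}$ are the pluriharmonic polynomials
\begin{equation}\label{eq:minors}
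z_{a1}z_{b2}-z_{b1}z_{a2}.
\end{equation}
In particular, this form is an eigenvector for $\rU(W_{1,\tau}\oplus W_{2,\tau})\cong\rU(2)$; compare \cite{KV}.

\section{Inner Product Formula}

\subsection{The Siegel--Weil Formula}
Let $\mathbb W$ be a skew-hermitian space of dimension $2$ or $4$. A \emph{Lagrangian} is a totally isotropic $E$-subspace $l\subset\mathbb W$ of half dimension. Let $\delta_l$ be the average of $\theta$ over the Heisenberg translations by $[V\otimes l]$. In the Schr\"odinger model attached to $V\otimes l$, this is evaluation at $0$. Put
\[
J(\varphi)=\int_{[G]}\theta(g\varphi)\,dg\qquad(\varphi\in\omega_{\mathbb W}).
\]

\begin{lem}\label{lem:SW}
If the archimedean part of $\varphi$ is a polynomial in the Fock model, then $J(\varphi)=\sum_l\delta_l(\varphi)$. The sum runs over the Lagrangians and converges absolutely. In particular, $J(\varphi)=0$ if $\mathbb W$ is not split.
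\end{lem}

\begin{proof}
Fourier expansion on $[\rU(1)]$ gives
\[
J(\varphi)=\sum_\chi\int_{[\rU(V)]}\theta(g\varphi)\chi(\det g)\,dg.
\]
We use the trivial splitting character for $\rU(V)$, as we may because $\dim\mathbb W$ is even. Suppose that the term of $\chi$ is non-zero. Let $d\leq4$ be the dimension at which $\chi\circ\det$ first has a non-zero theta lift in the Witt tower of $\mathbb W$.

If $d>0$, this lift is cuspidal by the tower property \cite{Ra}, and hence unitary. Take an unramified split place. The absolute values of the Satake parameters of $\chi\circ\det$ have exponents $(N-1)/2,\ldots,-(N-1)/2$. In the correspondence for $\GL_d\times\GL_N$ (see \cite{Mi}), these are obtained from the exponents on $\GL_d$, up to sign, by adjoining $(N-d-1)/2,\ldots,-(N-d-1)/2$. The lift therefore has an exponent of absolute value $(N-1)/2$. This is impossible, since the exponents of a unitary unramified representation of $\GL_d$ have absolute value at most $(d-1)/2$.

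Thus $d=0$, so $\mathbb W$ is split and $\chi=1$. Since $N>\dim\mathbb W$, the remaining term is given by Weil's Siegel formula in its range of absolute convergence \cite{We}.
\end{proof}

\subsection{Cup Products}
Let $W=W_1\oplus W_2$ and $W'=W_3\oplus W_4$ be orthogonal sums of lines. The wedge product extends $\vartheta$ to maps from $\omega_{W,f}$ and $\omega_{W',f}$ to closed two-forms. For $\Phi\in\omega_{W,f}$ and $\Psi\in\omega_{W',f}$, let $I(\Phi,\Psi)$ be the mean value of
\[
\vartheta(\Phi)\wedge\overline{\vartheta(\Psi)}\wedge\kappa^{n-2}/\kappa^n.
\]
The average of $\vartheta(\Phi)$ over $[G]$ is an invariant two-form. We write it as $\beta(\Phi)\kappa$. The number $\beta(\Phi)$ is the mean value of $\vartheta(\Phi)\wedge\kappa^{n-1}/\kappa^n$, so it depends only on the cohomology class.

At a real place $\sigma$, give $W_\sigma$ the norm whose square is $|\pr{w_1,w_1}|+|\pr{w_2,w_2}|$, and do the same for $W'_\sigma$. For an isometry $\gamma:W\to W'$, write $e^{t_\sigma(\gamma)}$ for its operator norm at $\sigma$. Then $t_\sigma(\gamma)\geq0$, with equality exactly when $\gamma$ preserves these norms.

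\begin{prop}\label{prop:inner}
There is a constant $C_n>0$ such that
\[
I(\Phi,\Psi)=\beta(\Phi)\overline{\beta(\Psi)}+\sum_{\gamma:W\to W'}I_\gamma(\Phi,\Psi).
\]
Here $\gamma$ runs over the $E$-linear isometries, and
\[
I_\gamma(\Phi,\Psi)=c(\gamma)(\gamma\Phi,\Psi),\qquad
|c(\gamma)|=C_n\prod_\sigma\bigl(\cosh t_\sigma(\gamma)\bigr)^{-N}.
\]
\end{prop}

\begin{proof}
Put $\mathbb W=W\oplus W'^-$ and
\[
\eta=\varphi_{W_1}\wedge\varphi_{W_2}\wedge\overline{\varphi_{W_3}}\wedge\overline{\varphi_{W_4}}\wedge\kappa^{n-2}/\kappa^n\in\omega_{\mathbb W,\infty}.
\]
Then $I(\Phi,\Psi)=J(\eta\otimes\Phi\otimes\overline\Psi)$, and we apply Lemma~\ref{lem:SW}.

A Lagrangian that meets $W$ non-trivially is the sum of an isotropic line of $W$ and an isotropic line of $W'$. By Lemma~\ref{lem:SW} for these two planes, such Lagrangians contribute $\beta(\Phi)\overline{\beta(\Psi)}$ in total. Every other Lagrangian is the graph $l$ of an isometry $\gamma$, and then $\delta_l(\varphi\otimes\overline{\varphi'})=(\gamma\varphi,\varphi')$. This gives the formula, with $c(\gamma)$ the archimedean factor.

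For vacuum vectors at $\sigma$, the matrix coefficient of $\gamma$ has absolute value $(\cosh t_\sigma(\gamma))^{-N}$. It remains to compare $\eta_\tau$ with the vacuum vector. If an isometry exists, then $\mathbb W_\tau$ has signature $(2,2)$. By \eqref{eq:minors}, the vector $\eta_\tau$ is an eigenvector for $\rU(2)\times\rU(2)$, and so is the vacuum vector. This group acts transitively on the Lagrangians of $\mathbb W_\tau$. Hence the ratio $C_n$ of the absolute values of $\delta_l$ on the two vectors is independent of $l$.

A permutation of the four lines changes $\eta_\tau$ only by a sign. We may therefore compute $C_n$ with $W_\tau=W'_\tau$ definite and $\gamma=1$. It is then a positive multiple of the squared norm of $\varphi_{W_1}\wedge\varphi_{W_2}$.
\end{proof}

\section{Local Computations}

For a skew-hermitian line $W$ over $E_v$ and a lattice $\Lambda\subset W$, put $\Lambda^\vee=\{w:\pr{w,\Lambda}\subset\fd_v^{-1}\}$. We call $\Lambda$ self-dual if $\Lambda=\Lambda^\vee$. If $v$ is non-split, the \emph{maximal lattice} is $\{w:\pr{w,w}\in\fd_v^{-1}\}$; it is contained in its dual.

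\subsection{Places Other Than $\fp$}

\begin{lem}\label{lem:away}
Let $W$ be a line over $E_v$. A function in $\cS(W^m)$ that is fixed by $u^\pm(b)$ for all integral $b$ is a linear combination of functions $\one_{\Lambda^m}$ with $\Lambda$ self-dual.
\end{lem}

\begin{proof}
Suppose first that $v$ is non-split, and let $\Lambda$ be the maximal lattice. Since $m\geq3$, the elementary matrices of $\SL_m(\cO_{E_v})$ are commutators of elements $u^+(b)$ and $u^-(b')$. They therefore preserve the support of the function. By \eqref{eq:unip}, we have $\pr{x_i,x_j}\in\fd_v^{-1}$ on the support whenever $i\neq j$. Replacing $x_j$ by $x_j+x_i$, we obtain $x_i\in\Lambda$.

The same argument applies to the Fourier transform. Thus the function is supported on $\Lambda^m$ and invariant under translation by $(\Lambda^\vee)^m$. It vanishes unless $\Lambda=\Lambda^\vee$, in which case it is a multiple of $\one_{\Lambda^m}$.

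If $v$ splits, the elements $u^\pm(b)$ generate $\SL_{2m}(\cO_{F_v})$. Use the model $\cS(F_v^{2m})$, in which this group acts linearly. Its invariants are spanned by the characteristic functions of the balls about $0$. Up to scalars, these are the translates of $\one_{\Lambda^m}$ by $\rU(W)\cong F_v^\times$, for a self-dual $\Lambda$.
\end{proof}

\subsection{The Place $\fp$}\label{ss:p}
In this subsection all spaces are over $E_\fP$. Let $|\cdot|$ be the absolute value, with value group $q^\Z$ and $q>1$. Fix a generator $d$ of $\fd_\fP$. On a skew-hermitian line, put
\[
\nm w=|d\pr{w,w}|^{1/2}.
\]
The maximal lattice is $\Lambda=\{\nm w\leq1\}$, and $\Lambda^\vee=\{\nm w\leq q^{1/2}\}$. On an orthogonal sum $W_1\oplus W_2$ we use the maximum norm. It satisfies
\begin{equation}\label{eq:dual}
\nm w=\max_{w'\neq0}\frac{|d\pr{w,w'}|}{\nm{w'}}.
\end{equation}

Give $Y=E_\fP^m\oplus E_\fP^m$ the norm $\nm{(x,\xi)}=\max_i\max(|x_i|,q^{-1/2}|\xi_i|)$. For a line $W$, the unit ball of $Y\otimes W$ is $A_W=\Lambda^m\oplus(\Lambda^\vee)^m$. All non-zero norms and distances below lie in $q^{\Z/2}$.

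A \emph{label} is an element of $(Y\otimes W)/A_W$, for some line $W$. For each label $v$, choose a representative $(x,\xi)$ and put
\[
\varepsilon_v(z)=\psi_E\Bigl(\sum_i\pr{z_i,\xi_i}\Bigr)\one_{x+\Lambda^m}(z).
\]
These functions form an orthogonal basis of $\cS(W^m)$. For $W=W_1\oplus W_2$, their tensor products form a basis indexed by the pairs $v=(v_1,v_2)$. Let $\gamma:W\to W'$ be an isometry of planes. Comparing the supports of the functions and of their Fourier transforms, we find
\begin{equation}\label{eq:support}
(\gamma\varepsilon_v,\varepsilon_{v'})\neq0\quad\Longrightarrow\quad
\gamma v=v'\ \text{ for suitable representatives of $v$ and $v'$.}
\end{equation}

\begin{lem}\label{lem:depth}
Let $W$ be a line. A function in $\cS(W^m)$ that is fixed by $u^\pm(b)$ for all $b\equiv0\pmod{\fP^r}$ is a combination of the $\varepsilon_v$ with $\nm v\leq q^{(r+1)/2}$.
\end{lem}

\begin{proof}
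There is an element of trace zero with valuation $r$ or $r+1$. Use its $\cO_{F_\fp}$-multiples as a diagonal entry of $b$. Then \eqref{eq:unip} gives $\pr{x_i,x_i}\in\fP^{-r-1}\fd_\fP^{-1}$ on the support of the function and on that of its Fourier transform. The function is consequently orthogonal to all other $\varepsilon_v$.
\end{proof}

For lines $D,D'\subset Y$, put $\rho(D,D')=\dist(y,D')/\nm y$, where $0\neq y\in D$. This is an ultrametric on the projective space of $Y$. A non-zero vector $v\in Y\otimes W$, with $W$ a line, determines a line $D_v\subset Y$.

\begin{dfn}
Let $t=q^{j/2}$ with $j\geq0$. Two labels $v,v'$, possibly for different lines $W$, are \emph{$j$-equivalent} if either $\nm v,\nm{v'}\leq t$, or
\[
\nm v=\nm{v'}>t\quad\text{and}\quad\rho(D_v,D_{v'})\leq t/\nm v.
\]
The equivalence classes are the \emph{$j$-blocks}. The class of the labels with $\nm v\leq t$ is the \emph{central} $j$-block.
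\end{dfn}

This does not depend on representatives. For $j\geq1$, a $j$-block is a union of $(j-1)$-blocks, which we call its \emph{children}.

Fix a $j$-block $B$ with $j\geq1$. If $B$ is central, put $\nm y_B=\nm y/t$ for $y\in Y$. Otherwise, let $s>t$ be the common norm of its labels, fix $D=D_v$ for one of them, and put
\[
\nm y_B=\max\bigl(\nm y/s,\ \dist(y,D)/t\bigr).
\]
For $v\in Y\otimes W$ and $w\in W$, write $v(w)=d\pr{v,w}\in Y$. If $v=(v_1,v_2)$ represents a pair of labels in $B$, then
\begin{equation}\label{eq:contract}
\nm{v(w)}_B\leq\nm w\qquad(w\in W_1\oplus W_2).
\end{equation}

\begin{dfn}
A pair $v$ of labels in $B$ is \emph{degenerate} if some $w\in W_1\oplus W_2$ satisfies
\[
|d\pr{w,w}|<\nm w^2\quad\text{and}\quad\nm{v(w)}_B<\nm w.
\]
\end{dfn}

Since $t>1$, degeneracy is independent of representatives.

\begin{prop}\label{prop:local}
Let $v$ and $v'$ be pairs of labels in $B$, and let $\gamma$ be an isometry of the corresponding planes with $(\gamma\varepsilon_v,\varepsilon_{v'})\neq0$.
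\begin{enumerate}
\item If $\gamma$ preserves the norms, then $v$ is degenerate if and only if $v'$ is.
\item If $\gamma$ does not preserve the norms, then $v'$ is degenerate.
\end{enumerate}
Moreover, the two labels of any degenerate pair lie in the same child of $B$.
\end{prop}

\begin{proof}
By \eqref{eq:support}, we may assume that $v'=\gamma v$. Then $v'(w)=v(\gamma^{-1}w)$, which proves (1).

For (2), there is $w$ with $\nm{\gamma^{-1}w}<\nm w$. Otherwise $\gamma$ would not increase any norm, and \eqref{eq:dual} would show that it does not decrease any norm either. For this $w$, we have
\[
|d\pr{w,w}|\leq\nm{\gamma^{-1}w}^2<\nm w^2,\qquad
\nm{v'(w)}_B\leq\nm{\gamma^{-1}w}<\nm w,
\]
where the second estimate is \eqref{eq:contract}.

Now let $v$ be degenerate, with witness $w=w_1+w_2$. The first inequality in the definition forces $\nm{w_1}=\nm{w_2}$; call this number $a$. Put $y_i=v_i(w_i)$, $z=y_1+y_2$ and $t'=q^{-1/2}t$. Then $\nm{y_i}=a\nm{v_i}$ and $\nm z_B<a$.

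If $B$ is central, this gives $\nm z\leq t'a$. Either both labels have norm at most $t'$, or both have norm $t$ and $\rho(D_{v_1},D_{v_2})\leq t'/t$.

If $B$ is not central, then $\nm z<sa$ and $\dist(z,D)<ta$. Since $\rho(D,D_{v_1})\leq t/s$, we obtain
\[
\dist(y_2,D_{v_1})=\dist(z,D_{v_1})\leq\max\bigl(\dist(z,D),\nm z\,t/s\bigr)<ta.
\]
Hence $\rho(D_{v_1},D_{v_2})\leq t'/s$. In every case the labels are $(j-1)$-equivalent.
\end{proof}

At the bottom of the tree we use a different property.

\begin{lem}\label{lem:bottom}
Let $B$ be a $0$-block. After one substitution from $\GL_m(\cO_{E_\fP})$, every $\varepsilon_v$ with $v\in B$ lies in $\cS(W^2)\otimes\one_{\Lambda^{m-2}}$, where $W$ is the line of $v$.
\end{lem}

\begin{proof}
There is a line $D\subset Y$ such that every label of $B$ has a representative in $D\otimes W$. Let $(x,\xi)$ span $D$. The group $\GL_m(\cO_{E_\fP})$ acts on $x$ by the standard representation and on $\xi$ by its conjugate dual. We first move $x$ to the first coordinate axis. Using $\GL_{m-1}$ on the other coordinates, we then move $\xi$ into the span of the first two axes.
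\end{proof}

\section{Nilpotent Quotients}

\subsection{Heights of Isometries}
Let $\cL$ be a set of representatives for the isometry classes of skew-hermitian $\cO_E$-lattices of rank one that are self-dual away from $\fp$ and maximal at $\fp$. Such a lattice satisfies $\pr{\Lambda,\Lambda}=\fd^{-1}$ or $\fP\fd^{-1}$. The class group of $E$ and the group $\cO_F^\times/N_{E/F}\cO_E^\times$ are finite, so $\cL$ is finite.

For $i=(\Lambda_1,\Lambda_2)\in\cL^2$, put $M_i=\Lambda_1\oplus\Lambda_2$. Let $\gamma:EM_i\to EM_k$ be an isometry, where $i,k\in\cL^2$. Define
\[
H_v(\gamma)=\bigl([\gamma M_{i,v}:\gamma M_{i,v}\cap M_{k,v}]\,[M_{k,v}:\gamma M_{i,v}\cap M_{k,v}]\bigr)^{1/2}
\]
for a finite place $v$, and
\[
H(\gamma)=\prod_{v\nmid\infty}H_v(\gamma)\prod_\sigma\cosh t_\sigma(\gamma).
\]
Then $H_v(\gamma)^{-1}$ is the inner product of the $L^2$-normalized characteristic functions of $\gamma M_{i,v}$ and $M_{k,v}$.

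\begin{lem}\label{lem:height}
We have $H(\gamma)=1$ if and only if $\gamma$ maps the two summands of $M_i$ onto those of $M_k$, in either order. Moreover, there is $m_0\geq3$, depending only on $E$ and $\fp$, such that
\begin{equation}\label{eq:small}
\sum_{i,k\in\cL^2}\ \sum_{\substack{\gamma:EM_i\to EM_k\\ H(\gamma)>1}}H(\gamma)^{-(m_0-2)}<1.
\end{equation}
\end{lem}

\begin{proof}
If $H(\gamma)=1$, then $\gamma M_i=M_k$, and $\gamma$ preserves the sum of the squared archimedean norms. A shortest non-zero vector of an orthogonal sum of lattices lies in one of the summands. Thus $\gamma$ maps one summand onto a summand, and it does the same for the other by orthogonality. The converse is clear.

If $H(\gamma)\leq T$, then some positive integer $a\leq T^2$ satisfies $a\gamma M_i\subset M_k$, and all archimedean operator norms of $\gamma$ are at most $2T$. The number of such $\gamma$ is bounded by a polynomial in $T$. The sum in \eqref{eq:small} therefore converges for large $m_0$, and it tends to $0$ by dominated convergence.
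\end{proof}

From now on, $m\geq m_0$.

\subsection{The Kernel of the Cup Product}
For $\Lambda\in\cL$ and $W=E\Lambda$, let $\cU_\Lambda$ be the space of vectors
\[
\phi\in\cS(W_\fp^m)\otimes\bigotimes_{v\neq\fp}\one_{\Lambda_v^m}\otimes\omega''_W
\]
such that $\varphi_W\otimes\phi$ is fixed by the isometry group $\mu$ of $\Lambda$. Put $\cU=\bigoplus_{\Lambda\in\cL}\cU_\Lambda$. For a block $B$, let $\cU_B\subset\cU$ consist of the vectors whose expansions in the basis $(\varepsilon_v)$ involve only labels in $B$. The group $\mu$ preserves every block. Hence $\cU$ is the direct sum of the spaces $\cU_B$ over the $0$-blocks.

\begin{lem}\label{lem:span}
If $\Gamma$ satisfies Condition $(H_{m,r})$ and $B$ is the central $(r+1)$-block, then $H^1(\Gamma,\C)\subset\vartheta(\cU_B)$.
\end{lem}

\begin{proof}
By Fact~\ref{fact:span}, it suffices to consider $\vartheta(\phi)$ with $\phi\in\omega_{W,f}^K$. Lemmas~\ref{lem:away} and~\ref{lem:depth} express $\phi$ as a finite sum of vectors attached to lattices that are self-dual away from $\fp$, with labels of norm at most $q^{(r+1)/2}$. Take the maximal lattice at $\fp$, and transport each resulting global lattice to its representative in $\cL$. The transport preserves $\theta$ and the norms of labels, and it changes $\varphi_W$ only by a scalar. Finally, averaging over $\mu$ does not change the theta series.
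\end{proof}

For a subspace $U\subset\cU$, let $R(U)$ be the kernel of the map $\bigwedge^2U\to\mathcal H^2$ given by $\phi\wedge\phi'\mapsto\vartheta(\phi)\wedge\vartheta(\phi')$.

\begin{prop}\label{prop:kernel}
If $B$ is a $0$-block, then $R(\cU_B)=0$. If $B$ is a $j$-block with $j\geq1$, then
\[
R(\cU_B)\subset\bigoplus_{B'\text{ a child of }B}\textstyle\bigwedge^2\cU_{B'}.
\]
\end{prop}

\begin{proof}
Regard $\Phi\in R(\cU_B)$ as an antisymmetric tensor, and write $\Phi=\sum_{i\in\cL^2}\Phi_i$. If $j\geq1$, let $\Phi_i^\circ$ be the orthogonal projection of $\Phi_i$ to the non-degenerate pairs of labels. By Proposition~\ref{prop:local}(1), this projection commutes with $\mu\times\mu$. If $j=0$, put $\Phi_i^\circ=\Phi_i$. By the last assertion of Proposition~\ref{prop:local}, it is enough to prove that all $\Phi_i^\circ$ vanish.

We claim that every isometry $\gamma:EM_i\to EM_k$ satisfies
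\begin{equation}\label{eq:decay}
|I_\gamma(\Phi_i,\Phi_k^\circ)|\leq C_nH(\gamma)^{-(m-2)}\nm{\Phi_i^\circ}\,\nm{\Phi_k^\circ}.
\end{equation}
At each finite $v\neq\fp$, the characteristic functions contribute $H_v(\gamma)^{-m}$. The archimedean factors are given by Proposition~\ref{prop:inner}, and $\gamma$ is unitary on all remaining tensor factors. It therefore suffices to examine $\fp$.

If $j=0$, Lemma~\ref{lem:bottom} supplies the factor $H_\fp(\gamma)^{-(m-2)}$, because the substitution in that lemma commutes with $\gamma$. Suppose that $j\geq1$. If $\gamma$ does not preserve the norms at $\fp$, the left side of \eqref{eq:decay} is zero by Proposition~\ref{prop:local}(2). If it preserves them, then $H_\fp(\gamma)=1$, and Proposition~\ref{prop:local}(1) allows us to replace $\Phi_i$ by $\Phi_i^\circ$. This proves \eqref{eq:decay}.

Choose $k$ with $\nm{\Phi_k^\circ}$ maximal. The form $\sum_i\vartheta(\Phi_i)$ is exact, so $\sum_i\beta(\Phi_i)=0$ and $\sum_iI(\Phi_i,\Phi_k^\circ)=0$. Proposition~\ref{prop:inner} now gives
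\[
\sum_i\ \sum_{\gamma:EM_i\to EM_k}I_\gamma(\Phi_i,\Phi_k^\circ)=0.
\]
By Lemma~\ref{lem:height}, there are $2|\mu|^2$ terms of height one. They come from the elements of $\mu\times\mu$, with or without the exchange of the two summands. All these terms are equal. Indeed, the vectors $\varphi_W\otimes\phi$ are fixed by $\mu$, and the exchange changes the sign of both $\Phi$ and the archimedean wedge product. Each term has absolute value $C_n\nm{\Phi_k^\circ}^2$. Estimating the other terms by \eqref{eq:decay} and \eqref{eq:small}, we obtain
\[
2|\mu|^2C_n\nm{\Phi_k^\circ}^2\leq C_n\nm{\Phi_k^\circ}^2.
\]
Thus $\Phi_k^\circ=0$.
\end{proof}

\subsection{Holonomy Lie Algebras}
Let $U$ be a finite-dimensional vector space and $R\subset\bigwedge^2U$ a subspace. Let $\fg(U,R)$ be the free Lie algebra on $U^*$ modulo the ideal generated by $R^\perp\subset\bigwedge^2U^*$. For $U'\subset U$, restriction of linear forms induces a surjection
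\begin{equation}\label{eq:surj}
\fg(U,R)\longrightarrow\fg\bigl(U',R\cap\textstyle\bigwedge^2U'\bigr).
\end{equation}

\begin{fact}[{\cite{Su}; see also \cite{SW}}]\label{fact:hol}
Let $\Gamma$ be a finitely generated group, let $U=H^1(\Gamma,\C)$, and let $R$ be the kernel of the cup product. There is a surjection of graded Lie algebras $\fg(U,R)\to\bigoplus_k\gr_k\Gamma\otimes\C$, and it is bijective in degrees $1$ and $2$.
\end{fact}

\begin{lem}\label{lem:Lie}
Suppose that $U=\bigoplus_aU_a$ and $R\subset\bigoplus_a\bigwedge^2U_a$. Put $R_a=R\cap\bigwedge^2U_a$. If every $\fg(U_a,R_a)$ is nilpotent of class at most $c$, then $\fg(U,R)$ is nilpotent of class at most $c+1$.
\end{lem}

\begin{proof}
Let $\fh_a\subset\fg(U,R)$ be the subalgebra generated by $U_a^*$. For $a\neq b$ we have $U_a^*\wedge U_b^*\subset R^\perp$, so the subalgebras $\fh_a$ commute with each other.

Let $\lambda_a\in\bigwedge^2U_a^*$ annihilate $R_a$. It extends to a linear form $\sum_b\lambda_b$ on $\bigoplus_b\bigwedge^2U_b$ that annihilates $R$. In $\fg(U,R)$ we then have $\lambda_a=-\sum_{b\neq a}\lambda_b$, so the image of $\lambda_a$ is central in $\fh_a$. Consequently $\fh_a$ modulo its center is a quotient of $\fg(U_a,R_a)$. Each $\fh_a$ thus has class at most $c+1$, and these commuting subalgebras span $\fg(U,R)$.
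\end{proof}

\subsection{The Main Theorem}

\begin{thm}\label{thm:main}
There is an integer $m_0$, depending only on $E$ and $\fp$, with the following property. If $\Gamma$ satisfies Condition $(H_{m,r})$ with $m\geq m_0$, then $\gr_k\Gamma$ is finite for every $k>r+2$.
\end{thm}

\begin{proof}
Take $m_0$ from Lemma~\ref{lem:height}, and let $B_0$ be the central $(r+1)$-block. It contains finitely many $0$-blocks. By Lemma~\ref{lem:span}, we can choose a finite-dimensional subspace $U_B\subset\cU_B$ for each of them so that the sum of the $\vartheta(U_B)$ contains $H^1(\Gamma,\C)$. For any block $B\subset B_0$, let $U_B$ be the sum of the chosen subspaces for the $0$-blocks in $B$.

We claim that $\fg(U_B,R(U_B))$ has class at most $j+1$ when $B$ is a $j$-block. For $j=0$, it is abelian by Proposition~\ref{prop:kernel}. The inductive step follows from the same proposition and Lemma~\ref{lem:Lie}.

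Choose $U'\subset U_{B_0}$ mapping isomorphically onto $H^1(\Gamma,\C)$. Since $H^2(\Gamma,\C)\to\mathcal H^2$ is injective, $R(U')$ corresponds to the kernel of the cup product of $\Gamma$. By \eqref{eq:surj} and Fact~\ref{fact:hol}, we have $\gr_k\Gamma\otimes\C=0$ for $k>r+2$. The abelian groups $\gr_k\Gamma$ are finitely generated, so they are finite in this range.
\end{proof}

\begin{cor}\label{cor:tower}
There is $n_0=n_0(E,\fp)$ such that the following statements hold for all $n\geq n_0$, all $\alpha$ and $\fn$, and all $r\geq0$.
\begin{enumerate}
\item Every torsion-free nilpotent quotient of $\Gamma(\fP^r,\fn)$ has class at most $r+2$. In particular, this group is not residually torsion-free nilpotent.
\item Its pro-$\ell$ completion is nilpotent for all but finitely many primes $\ell$.
\item Suppose that $E=\Q(\zeta_5)$, $\fP=(1-\zeta_5)$ and $\alpha=(1-\sqrt5)/2$. Then $b_1(\Gamma(\fP^r))\to\infty$, and for all large $r$ the Malcev Lie algebra of $\Gamma(\fP^r)$ is finite-dimensional and non-abelian.
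\end{enumerate}
\end{cor}

\begin{proof}
The quadratic lattices $\Z^{8a+1}$ and $E_8^a\oplus\Z$ lie in the same genus, and $E_8$ is hyperbolic over every $\Z_\ell$. If $n\geq2m_0+9$, the span of the first $n$ basis vectors of $L$ therefore contains a hyperbolic frame of size $m_0$ at every finite place. The associated elements $u^\pm(b)$ fix the last basis vector. By strong approximation, $\Gamma=\Gamma(\fP^r,\fn)$ satisfies Condition $(H_{m_0,r})$.

In a torsion-free nilpotent quotient of class $c$, the last non-trivial term of the lower central series is an infinite quotient of $\gr_c\Gamma$. Hence $c\leq r+2$. Since $\Gamma$ is not nilpotent, (1) follows. If $\ell$ does not divide $|\gr_{r+3}\Gamma|$, every finite $\ell$-quotient of $\Gamma$ has class at most $r+2$. This proves (2).

In (3), the lattice $L$ is unimodular and $E/F$ is unramified at the finite places other than $\fp$. The different is generated by $(\zeta_5-\zeta_5^{-1})^3$, which has trace zero. Hence $\cL$ contains a self-dual lattice $\Lambda$. For $v\neq\fp$ the dual pair is unramified, so the Weil representation has an $\SU(L_v)$-fixed vector. Fix these vectors, and fix a $\mu$-eigenvector in the $\fp$-component of $\omega''_{E\Lambda}$.

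The group $\mu$ acts freely on the labels of sufficiently large norm, and each orbit then gives a non-zero vector of $\cU_\Lambda$. The $0$-blocks contain arbitrarily many such orbits. By Proposition~\ref{prop:kernel}, the map $\vartheta$ is injective on $\cU_B$ for every $0$-block $B$ with $\dim\cU_B\geq2$. The resulting forms are invariant under $\Gamma(\fP^r)$ for large $r$. Thus $b_1(\Gamma(\fP^r))\to\infty$.

Put $\Gamma_0=\SU(L)$, and let $H_r$ be the space of holomorphic one-forms for $\Gamma(\fP^r)$. These spaces form an increasing sequence of finite-dimensional unitary $\Gamma_0$-modules of unbounded dimension. Their numbers of irreducible constituents therefore tend to infinity, and so does $\dim(H_r\otimes\overline{H_r})^{\Gamma_0}$. The cup product maps this invariant space into the fixed finite-dimensional space $H^2(\Gamma_0,\C)$. It has a non-zero kernel for large $r$, and then $\gr_2\Gamma(\fP^r)\otimes\C\neq0$ by Fact~\ref{fact:hol}. Together with Theorem~\ref{thm:main}, this proves (3).
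\end{proof}

\end{document}
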